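\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}

\title{Hilbert's Nullstellensatz and Dimension\\
in Deterministic Time $d^{O(n)}$ over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
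We give a deterministic algorithm that, given $s$ polynomials of degree at most
$d$ in $n$ variables over $\F_q$, computes the dimension of their set of common
zeros in $\ov{\F}_q^{\,n}$ in time $(sd^n\log q)^{O(1)}$. In particular, it
decides whether a common zero exists. This running time was known for randomized
algorithms, and for deterministic algorithms in characteristic zero. In positive
characteristic, the best deterministic bound known to us was $d^{O(n^2)}$.

The algorithm chooses hypersurfaces that evade the components of a variety. A
lower bound of Guo rules out doing this with a small family fixed in advance for
all varieties of the relevant degree, so we make the choices adaptively. In small
characteristic, we replace the Chow form of a component by a polynomial of degree
less than $nd$, which we detect with the Cartier operator. In large
characteristic, we pass to an auxiliary variety whose bad fibers are avoided by
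an explicit curve.

As a by-product, we obtain a criterion for algebraic independence that holds in
every positive characteristic and is a single linear system of size $d^{O(n)}$.
\end{abstract}

\section{Introduction}

Let $f_1,\dots,f_s$ be polynomials of degree at most $d\geq2$ in $n$ variables
over a field $K$, and let $V=\V(f_1,\dots,f_s)$ be their set of common zeros in
$\ov K^n$. The \emph{Nullstellensatz problem} asks whether $V$ is empty, and the
\emph{dimension problem} asks for $\dim V$. Such a system can have $d^n$ isolated
solutions, and a running time polynomial in $d^n$ is the usual benchmark for both
problems.

Randomized algorithms meet this benchmark over every field \cite{Ier89,GH93}.
They intersect $V$ with a random affine subspace and solve the finite system that
remains. The general deterministic algorithms take time $d^{O(n^2)}$
\cite{CG83,Ier89,GH93}. In characteristic zero, Chistov \cite{Chi96} closed this
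gap using real algebraic geometry. His method depends on the ordering of the real
numbers. To our knowledge, the problem has remained open in positive
characteristic, even for deciding whether quadratic equations over $\F_2$ have a
solution in $\ov{\F}_2$. We solve it for all finite fields.

\subsection{Evading a Variety Given by Equations}

The randomness is used to find a subspace that \emph{evades} $V$, meaning that it
meets each component in no more than the expected dimension. Guo \cite{Guo24}
treated this as a hitting problem: the bad subspaces are the zeros of one
polynomial, the \emph{Chow form}, so it suffices to find a point where that
polynomial is nonzero. He constructed explicit evasive families for varieties of
bounded degree. Andrews and Garg \cite{AG26} then obtained families of size
$(n\Delta+1)^{r+1}$ for dimension $r$ and degree $\Delta$, by taking one
hyperplane at a time from the moment curve.

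For our inputs, $\Delta$ can be $d^{n/2}$ while $r=n/2$. These families then have
size $d^{\Theta(n^2)}$. This is unavoidable for families that handle all
projective varieties of that dimension and degree, which need at least
$\binom{\Delta+r+1}{r+1}$ members \cite{Guo24}.

However, each single step has only $d^{O(n)}$ candidates. If we could
\emph{recognize} a good candidate, the costs of the steps would add instead of
multiply. The difficulty is that $V$ is affine. After homogenization, the
equations may acquire components and nilpotents at infinity that hide the
components we care about. Most of this paper is about seeing past them.

\subsection{Our Results}

Polynomials are given by their lists of coefficients, and $\F_q$ is given by an
irreducible polynomial over its prime field. We put $\dim\emptyset=-\infty$.

\begin{theorem}[Main Theorem]\label{thm:main}
There is a deterministic algorithm that, given
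$f_1,\dots,f_s\in\F_q[x_1,\dots,x_n]$ of degree at most $d\geq2$, computes
$\dim\V(f_1,\dots,f_s)$ with $(sd^n\log q)^{O(1)}$ bit operations.
\end{theorem}

The theorem combines two algorithms whose ranges of characteristics are
complementary.

\begin{theorem}[Small characteristic]\label{thm:small}
Over $\F_q$ of characteristic $p$, the dimension can be computed
deterministically with $(p\,s\,d^n\log q)^{O(1)}$ bit operations.
\end{theorem}

\begin{theorem}[Large characteristic]\label{thm:large}
There is an absolute constant $C$ with the following property. Over any field $K$
of characteristic zero or greater than $d^{Cn}$, the dimension can be computed
deterministically with $(sd^n)^{O(1)}$ arithmetic operations and zero tests in
$K$.
\end{theorem}

\begin{rem}
No assumption is made on the input. The ideal need not be radical, and $V$ need
not be equidimensional or well behaved at infinity. Neither algorithm factors
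polynomials over a field of large characteristic.
\end{rem}

\subsubsection{Radical Membership and Evasive Subspaces}

\begin{corollary}\label{cor:apps}
Within the time bound of Theorem~\ref{thm:main}, one can deterministically
\begin{enumerate}
\item decide whether a given polynomial of degree at most $d$ vanishes on $V$;
\item if $V\neq\emptyset$, find an affine subspace $L$ of codimension $\dim V$,
defined over a finite extension of $\F_q$, such that $V\cap L$ is finite and
nonempty.
\end{enumerate}
\end{corollary}

\subsubsection{Algebraic Independence}

The Jacobian criterion for algebraic independence fails in small characteristic.
Searching for an annihilating polynomial always works, but leads to a linear
system of size $d^{O(n^2)}$. Our method gives a smaller system.

Let $f_1,\dots,f_n\in K[x_1,\dots,x_n]$ have degree at most $d$. Homogenize each
to degree $d$ with a variable $x_0$, and take new variables $x_1',\dots,x_n'$.
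Write
\begin{equation}\label{eq:bez}
g_i:=f_i^{\mathrm h}(x_0,x)-f_i^{\mathrm h}(x_0,x')=\sum_{j=1}^nM_{ij}\,(x_j-x_j'),
\end{equation}
where the $M_{ij}$ are forms of degree $d-1$.

\begin{theorem}\label{thm:indep}
Let $K$ be any field of positive characteristic. Then $f_1,\dots,f_n$ are
algebraically independent over $K$ if and only if $\det M\notin(g_1,\dots,g_n)$
in $K[x_0,x,x']$. Consequently, the transcendence degree of $s$ polynomials of
degree at most $d$ in $n$ variables can be computed deterministically with
$(sd^n)^{O(1)}$ operations in $K$.
\end{theorem}

\subsection{Proof Overview}

\paragraph{Overview of the proof of Theorem~\ref{thm:small}.}
We build a regular sequence $g_1,g_2,\dots$ from linear combinations of the
$f_i$. At each step we must decide whether a candidate $g$ vanishes on an affine
component $Z$ of $\V(g_1,\dots,g_c)$.

\subparagraph{A small substitute for the Chow form.}
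The Chow form of $Z$ has too many coefficients to write down. But any point where
it is nonzero gives a finite projection of $Z$. Taking a trace along this
projection produces a form $w$ of degree only $c(d-1)$ that detects $Z$ modulo
the homogenized ideal. The projection is needed only in the analysis.

\subparagraph{Removing what lies at infinity.}
Other forms of this degree are supported at infinity. They are killed by $x_0^N$,
but $N$ may be exponential, so direct linear algebra is too expensive. The
Cartier operator preserves the contribution of $w$ and divides $N$ by $p$. On its
stable image, therefore, $N=1$ suffices.

\paragraph{Overview of the proof of Theorem~\ref{thm:large}.}
Here the Cartier operator is too costly, and we find a point on every component
instead. We take limits of critical points of a function
$\sum_i\alpha_i\log h_i$. A choice of $\alpha$ is bad if some critical point
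escapes to the boundary. As with Chow forms, the bad choices lie on a
hypersurface. A residue computation shows that every bad $\alpha$ satisfies a
linear relation over the prime field. Hence the moment curve is not contained in
the bad set, and $d^{O(n)}$ of its points suffice.

\subsection{Other Related Work}

For \emph{projective} varieties, emptiness is a rank computation \cite{Laz81}.
The use of low-degree elements of the canonical module to detect projective
dimension is, as far as we know, due to Chardin \cite{Cha00}. Our contribution is
the affine case. In characteristic zero, Koiran \cite{Koi97} and Rojas
\cite{Roj00} gave deterministic algorithms in which arithmetic on large integers
has unit cost. Recent work \cite{AGOS26} uses Chow forms to place geometric
problems in the counting hierarchy; that is a different measure from the exponent
of the running time. Earlier criteria for algebraic independence in positive
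characteristic appear in \cite{MSS14,PSS18}, and the problem is in
$\mathrm{AM}\cap\mathrm{coAM}$ for circuits over finite fields \cite{GSS19}.

Several of our ingredients are borrowed. The form $w$ is the classical
fundamental class, written through B\'ezoutians and traces as in \cite{SS75}. The
operator of Section~\ref{sec:small} goes back to Fedder \cite{Fed83}; stable
images are studied in \cite{BB11}, and the contraction of degrees is used in
\cite{BMS08}. The recurrence in Lemma~\ref{lem:coeff} is Harvey's \cite{Har15}.
Lemma~\ref{lem:limit} follows Canny \cite{Can90}, with coordinates recovered as
in \cite{Rou99}. Logarithmic critical points are studied in \cite{FK00,Huh13},
and the linear nature of their bad parameters, in characteristic zero, in
\cite{SV23}.

\paragraph{Organization of the paper.}
Section~\ref{sec:pre} collects tools. Section~\ref{sec:main} proves the Main
Theorem and Corollary~\ref{cor:apps}. Section~\ref{sec:indep} proves
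Theorem~\ref{thm:indep}, and Section~\ref{sec:open} lists open problems.

\section{Preliminaries and Notations}\label{sec:pre}

Varieties are taken over an algebraically closed field and may be reducible. A
\emph{component} is an irreducible component. The degree of a variety is the sum
of the degrees of its components. We use the following facts from \cite{Hei83}:
$\deg(X\cap Y)\leq\deg X\cdot\deg Y$; linear projections do not increase the
degree; and a subvariety of $\A^n$ defined by polynomials of degree at most $d$
has degree at most $d^n$.

After Gaussian elimination, we may assume $s\leq(d+1)^n$. Since $d\geq2$, this
quantity, $2^{O(n)}$, and $\binom{O(nd)}{O(n)}$ are all $d^{O(n)}$.

\subsection{The Moment Curve and Curve Selection}

A nonzero linear form in $m$ variables vanishes at
$(1,\gamma,\dots,\gamma^{m-1})$ for at most $m-1$ values of $\gamma$. So any
$(m-1)D+1$ points of this \emph{moment curve} hit the Chow form of a set of $D$
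points, which is a product of $D$ linear forms. We write
\[
f_\gamma:=f_1+\gamma f_2+\dots+\gamma^{s-1}f_s.
\]

\begin{lemma}\label{lem:curve}
Let $Y$ be an irreducible projective variety of positive dimension, let
$Y'\subsetneq Y$ be closed, and let $\omega\in Y$. There is an irreducible curve
in $Y$ through $\omega$ that is not contained in $Y'$ and has degree at most
$\deg Y$.
\end{lemma}

\begin{proof}
Intersect with $\dim Y-1$ general hyperplanes through $\omega$. None of them
contains a positive-dimensional component of the preceding section of $Y$ or of
$Y'$. The final section of $Y$ has pure dimension one, and that of $Y'$ is
finite. Take a component through $\omega$.
\end{proof}

\subsection{Coefficients of High Powers}

\begin{lemma}\label{lem:coeff}
Let $g_1,\dots,g_c\in\F_q[x_0,\dots,x_n]$ be forms of degree $d$, where
$c\leq n$, and let $p$ be the characteristic. Any specified coefficient of
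$(g_1\cdots g_c)^{p-1}$ can be computed in time $(p\,d^n\log q)^{O(1)}$.
\end{lemma}

\begin{proof}
First let $H\in\Z[X_1,\dots,X_\nu]$ be a form of degree $d$. We compute the
coefficient of $X^u$ in $H^E$, where $|u|=Ed$. Put
\[
G=\sum_iX_i^d,\qquad P_b=G^{E-b}H^b,\qquad h=\nu(d-1)+1.
\]
Fix $w\in u+\N^\nu$ with $|w-u|=h$. For $z\in\N^\nu$ with $|z|=h$, let $v_b(z)$
be the coefficient of $X^{w-z}$ in $P_b$, taken to be zero if an exponent is
negative. There are $d^{O(\nu)}$ such $z$. Each $v_0(z)$ is zero or a multinomial
coefficient, and we want $v_E(w-u)$.

With $\theta_i=X_i\,\partial/\partial X_i$ and $b<E$, we have
\[
(E-b)\,d\,X_i^dP_{b+1}=\theta_i(HP_b)-(b+1)\,\theta_i(H)\,P_b .
\]
Given $z$, choose $i$ with $z_i\geq d$, and obtain $z'$ by subtracting $d$ from
$z_i$. Compare the coefficients of $X^{w-z'}$. The left side gives
$(E-b)\,d\,v_{b+1}(z)$. The right side gives an explicit integer combination of
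the $v_b(z'+y)$ with $|y|=d$. This computes $v_{b+1}$ from $v_b$. All the values
are coefficients of the $P_b$, so the total time is polynomial in $E$, $d^\nu$,
and the bit-length of $H$.

Now lift the $g_j$ to forms $\tilde g_j$ with coefficients in $\Z[t]$, where $t$
lifts the generator of $\F_q$. Take $H=\sum_jY_j\tilde g_j$, of degree $d+1$ in
$n+1+c$ variables, and $E=c(p-1)$. The coefficient of $(Y_1\cdots Y_c)^{p-1}$ in
$H^E$ is
\[
\frac{E!}{((p-1)!)^c}\,(\tilde g_1\cdots\tilde g_c)^{p-1}.
\]
Run the procedure above at enough small integer values of $t$ and interpolate.
Then divide by the multinomial coefficient in $\Z[t]$, and reduce to $\F_q$.
\end{proof}

\subsection{Limits of Isolated Solutions}

We represent a finite set of points by a list of pairs. Each pair consists of a
squarefree $\pi\in K[t]$ and a tuple of polynomials giving the coordinates at the
roots of $\pi$. An algorithm using field operations and zero tests can be run at
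all these roots at once, with overhead polynomial in $\deg\pi$: compute modulo
$\pi$, and split $\pi$ by a gcd at each zero test \cite{DDD85}. In particular,
we can filter a finite set by equations and inequations.

\begin{lemma}\label{lem:limit}
Let $F_1,\dots,F_\nu\in K[\eta,w_1,\dots,w_\nu]$ have degree at most $d$, let
$m\leq\nu$, and put $D=(d+1)^\nu$. Suppose that $K$ has characteristic zero or
greater than $mD$. With $d^{O(\nu)}$ operations, one can compute a finite set
$P\subseteq\ov K^m$ with the following property. If $w$ is an isolated solution
of $F=0$ over $\ov{K((\eta))}$, and $w_1,\dots,w_m$ have finite limits at
$\eta=0$, then the tuple of these limits lies in $P$.
\end{lemma}

\begin{proof}
The algebra $K[\eta,\xi,w]/(w_i^{d+1}-\xi F_i:i\leq\nu)$ is free of rank $D$ over
$K[\eta,\xi]$, with the usual monomial basis. Each reduction step lowers the
degree in $w$. So the matrix $M_i$ of multiplication by $w_i$ has entries of
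degree polynomial in $\nu d$, and can be computed within the stated bound. The
polynomial
\[
\chi(u_0,\dots,u_m)=\det\Big(u_0\,\mathrm{Id}+\sum_{i\leq m}u_iM_i\Big)
\]
is the product of the forms $u_0+\sum_iu_iw_i$ over the $D$ solutions, counted
with multiplicity.

Take the leading coefficient of $\chi$ in $\xi$, and let $\chi_0\in K[u]$ be the
lowest nonzero coefficient in $\eta$ of the result. Both operations preserve the
property of being a product of $D$ linear forms over an algebraic closure. By
Krull's theorem, an isolated solution of $F=0$ lies on a curve of solutions of
$F_i=\xi^{-1}w_i^{d+1}$ along which $\xi^{-1}$ is not constant. Hence each
required limit $a$ gives a factor $u_0+\sum_iu_ia_i$ of $\chi_0$.

Evaluate $\chi$ at $mD+1$ points of the moment curve. At least one of them hits
$\chi_0$, so these values identify the monomial in $\xi,\eta$ whose coefficient
is $\chi_0$. We can now evaluate $\chi_0$ anywhere, and interpolate its
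restriction to any plane.

For $mD+1$ values of $\gamma$, consider
$\chi_0(u_0,\gamma,\dots,\gamma^m)$, skipping $\gamma$ if this is zero. At each
root $u_0$ of multiplicity $\mu$, output the point with coordinates
\[
\big(\partial_{u_i}\partial_{u_0}^{\mu-1}\chi_0\big)\big/
\big(\partial_{u_0}^{\mu}\chi_0\big),\qquad i=1,\dots,m.
\]
This needs only squarefree decomposition. For a given $a$, all but $mD$ values of
$\gamma$ make every factor not proportional to $u_0+\sum_iu_ia_i$ nonzero at
$(-\sum_i\gamma^ia_i,\gamma,\dots,\gamma^m)$. For those values the formula
returns $a$.
\end{proof}

\subsection{Generalized Fractions and the Cartier Operator}\label{sec:cartier}

Let $(S,\nn)$ be a regular local ring of dimension $c$. A system of parameters
$a=(a_1,\dots,a_c)$ and an element $b\in S$ define a class
$[b/a]\in H^c_\nn(S)$. We use three standard facts; see \cite{Kun08,BH98}.
\begin{itemize}
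\item $[b/a]=0$ if and only if $b\in(a)$.
\item If $a'=Ma$ is another system of parameters, then $[b/a]=[b\det M/a']$.
\item A flat local map $S\to S'$ for which $\nn S'$ is the maximal ideal induces
an injection on these modules.
\end{itemize}

Let $R=K[x_0,\dots,x_n]$, with $K$ perfect of characteristic $p$. The
\emph{Cartier operator} $\kappa:R\to R$ is the additive map that sends
$\lambda\,x^{pu}(x_0\cdots x_n)^{p-1}$ to $\lambda^{1/p}x^u$ and kills all other
monomials. It satisfies $\kappa(b^pw)=b\,\kappa(w)$. If $J$ is the Jacobian
determinant of any $b_0,\dots,b_n\in R$, then
\begin{equation}\label{eq:cartier}
\kappa\big((b_0\cdots b_n)^{p-1}J\big)=J.
\end{equation}
This is the top-degree case of the fact that the inverse Cartier isomorphism is
multiplicative and sends $\dd b$ to $b^{p-1}\dd b$ \cite[Section~1.3]{BK05}.

For a prime $\pp$ of height $c$, the map $\kappa$ extends to $R_\pp$. By
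functoriality it acts on $H^c_\pp(R_\pp)$. For \emph{every} system of parameters
$a$, this action is given by
$\kappa[b/(a_1^p,\dots,a_c^p)]=[\kappa(b)/a]$.

\section{Proof of the Main Theorem}\label{sec:main}

We assume throughout that some $f_i$ is nonzero, since otherwise $\dim V=n$.

\subsection{Small Characteristic}\label{sec:small}

Let $K=\F_q$ and $R=K[x_0,\dots,x_n]$, and put $\ov R=R\otimes_K\ov K$. Let
$g_1,\dots,g_c\in R$ be forms of degree $d$, where $1\leq c\leq n$. Write $I$ for
the ideal they generate in either ring, and put $\sigma=c(d-1)$.

For $T\subseteq\{0,\dots,n\}$ of size $n+1-c$, put $x_T=\prod_{i\in T}x_i$ and
\[
\varphi_T(w):=\kappa\big((x_T\,g_1\cdots g_c)^{p-1}w\big).
\]
Then $\varphi_T(b^pw)=b\,\varphi_T(w)$, and therefore $\varphi_T(I)\subseteq I$.
If $w$ has degree $\sigma$, then the argument of $\kappa$ has degree
$(p-1)(n+1)+p\sigma$. So $\varphi_T$ maps the space $R_\sigma$ of forms of degree
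$\sigma$ to itself.

\subsubsection{A Low-Degree Witness for a Component}

\begin{lemma}\label{lem:witness}
Let $\pp\subseteq\ov R$ be a minimal prime of $I$ of height $c$. There are a set
$T$ and a form $w\in\ov R_\sigma$ such that $\pp w\subseteq I$ and
$\varphi_T^e(w)\notin I\ov R_\pp$ for all $e\geq0$.
\end{lemma}

\begin{proof}
Let $Z\subseteq\PP^n$ be the variety of $\pp$, and let $k=n-c$ be its dimension.
Choose $a_1,\dots,a_c\in\pp$ that generate $\pp\ov R_\pp$. For linear forms
$\ell=(\ell_0,\dots,\ell_k)$, let $J_\ell$ be the Jacobian determinant of
$(\ell,a)$, and define
\[
\delta_\ell:=[J_\ell/a]\in H^c_\pp(\ov R_\pp).
\]
This class is multilinear and alternating in $\ell$. Write $\delta_T$ for the
class of the coordinates indexed by $T$. Since $\ov K$ is perfect, the Jacobian
matrix of $a$ has rank $c$ modulo $\pp$. Hence $\delta_T\neq0$ for some $T$,
which we fix.

\emph{Step 1: general $\ell$.} Suppose that $J_\ell\notin\pp$ and that the Chow
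form of $Z$ is nonzero at $\ell$, that is, $Z\cap\V(\ell)=\emptyset$. These
conditions define a dense open set of tuples. We show that
\begin{equation}\label{eq:rep}
\delta_\ell=[w/g]\quad\text{for some }w\in\ov R_\sigma
\text{ with }\pp w\subseteq I.
\end{equation}
Complete $y=\ell$ to coordinates $(y,z_1,\dots,z_c)$. Then $J_\ell$ is a nonzero
constant times $\det(\partial a/\partial z)$, and we ignore this constant. The
ring $\ov R/\pp$ is finite over $\ov K[y]$. Its fraction field is separable over
$L=\ov K(y)$, because $J_\ell\notin\pp$. As $\ov K[y]$ is normal, the field trace
gives a degree-preserving map $\mathrm{Tr}:\ov R/\pp\to\ov K[y]$. Extend it
coefficientwise to an $\ov R$-linear map $(\ov R/\pp)[z]\to\ov K[y,z]=\ov R$.

Let $\bar z$ be the image of $z$ in $\ov R/\pp$. Since $g(y,\bar z)=0$, divided
differences give
\[
g(y,z)=B(y,z,\bar z)\,(z-\bar z),
\]
where $B$ is a $c\times c$ matrix of forms of degree $d-1$. Put
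$w=\mathrm{Tr}(\det B)\in\ov R_\sigma$. By Cramer's rule,
$(z_i-\bar z_i)\det B$ lies in the ideal generated by the $g_j(y,z)$. If
$h\in\pp$, then $h(y,z)=h(y,z)-h(y,\bar z)$ lies in $(z-\bar z)$. So $h\det B$
lies in the ideal generated by the $g_j(y,z)$ as well. Taking traces gives
$hw\in I$.

To compute $[w/g]$, let $L'$ be a Galois closure of the fraction field over $L$.
Pass from $\ov R_\pp$ to the localization of $L'[z]$ at $(z-\bar z)$. This
extension is flat, and $\pp$ generates its maximal ideal by separability. Now
\[
w=\sum_{\bar z'}\det B(y,z,\bar z'),
\]
where $\bar z'$ runs over the distinct conjugates of $\bar z$. If
$\bar z'\neq\bar z$, then some $z_i-\bar z_i'$ is a unit, so that term lies in
$(g)$. The remaining term gives $[w/g]=[1/(z-\bar z)]$. Also $a=A\,(z-\bar z)$
for a matrix $A$ congruent to $\partial a/\partial z$ modulo the maximal ideal
$(a)$. Hence $[1/(z-\bar z)]=[\det A/a]=\delta_\ell$. This proves \eqref{eq:rep}.

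\emph{Step 2: the coordinate tuple.} The products
$\ell_0\wedge\dots\wedge\ell_k$, for $\ell$ in a dense open set, span
$\bigwedge^{k+1}\ov R_1$. By linearity, \eqref{eq:rep} therefore holds for
$\delta_T$ too. Let $w$ be the resulting form.

\emph{Step 3: invariance.} Consider the operator
$\Phi(\beta)=\kappa(x_T^{p-1}\beta)$ on $H^c_\pp(\ov R_\pp)$. Computing with the
parameters $g$ gives $\Phi[b/g]=[\varphi_T(b)/g]$ for every $b$. Computing with
the parameters $a$ and using \eqref{eq:cartier} gives $\Phi(\delta_T)=\delta_T$.
Thus $[\varphi_T^e(w)/g]=\delta_T\neq0$ for every $e$.
\end{proof}

\subsubsection{Recognizing an Evasive Hypersurface}

The map $\varphi_T$ acts on the finite space $(R/I)_\sigma$. The images of its
iterates form a decreasing chain of $K$-subspaces, which stabilizes within
$\dim_K(R/I)_\sigma$ steps. Let $U_T$ be the stable image. Then $\varphi_T$ maps
$U_T$ onto itself, so it permutes this finite set. The corresponding stable image
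over $\ov K$ is $U_T\otimes_K\ov K$.

\begin{proposition}\label{prop:test}
Suppose that the affine variety $X=\V(I)\setminus\V(x_0)$ is empty or has pure
codimension $c$. A form $g\in R_d$ vanishes on some component of $X$ if and only
if there are $T$ and $u\in U_T$ with
\begin{equation}\label{eq:test}
gu=0\quad\text{and}\quad x_0u\neq0\qquad\text{in }R/I.
\end{equation}
This can be decided in time $(p\,d^n\log q)^{O(1)}$.
\end{proposition}

\begin{proof}
Suppose $g$ vanishes on a component, with homogeneous prime $\pp$. Then
$g\in\pp$ and $x_0\notin\pp$. Take $T,w$ from Lemma~\ref{lem:witness}, and put
$u=\varphi_T^e(w)$ for large $e$. Its class lies in $U_T\otimes\ov K$. We have
\[
gu=\varphi_T^e(g^{p^e}w)\in I.
\]
Also $x_0u\notin I$, since $u\notin I\ov R_\pp$. So multiplication by $x_0$ is
nonzero on the kernel of $g$ in $U_T\otimes\ov K$. This statement of linear
algebra descends to $K$.

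Conversely, suppose $g$ vanishes on no component of $X$. The ring $(R/I)_{x_0}$
is zero or a complete intersection, so it has no embedded primes. Multiplication
by $g$ is therefore injective on it. If $u\in U_T$ and $gu=0$, then $x_0^Nu=0$
for some $N$. Since $\varphi_T$ permutes the finite set $U_T$, there is $e$ with
$p^e\geq N$ and $\varphi_T^e(u)=u$. Then
\[
x_0u=\varphi_T^e(x_0^{p^e}u)=0,
\]
so \eqref{eq:test} fails.

For the running time, there are at most $2^{n+1}$ sets $T$, and $R_\sigma$ and
$R_{\sigma+d}$ have dimension $d^{O(n)}$. In the monomial basis, the entries of
$\varphi_T$ are $p$-th roots of specified coefficients of
$(g_1\cdots g_c)^{p-1}$. Lemma~\ref{lem:coeff} computes them. The rest is linear
algebra over $\F_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Extend $K$, if necessary, so that it contains a set $\Gamma$ of $(s-1)d^n+1$
elements. An irreducible polynomial of a given degree over $\F_q$ can be found
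deterministically in time polynomial in that degree, $p$, and $\log q$
\cite{Sho90}.

We maintain linear combinations $g_1,\dots,g_c$ of the $f_i$ such that
$X_c=\V(g_1,\dots,g_c)\subseteq\A^n$ is empty or has pure codimension $c$. Start
with a nonzero $f_i$. All polynomials are homogenized to degree $d$ when we apply
Proposition~\ref{prop:test}.

At stage $c$, apply the test with $g=0$ to decide whether $X_c$ is empty. If it
is, then $V$ is empty. Otherwise, test $f_\gamma$ for every $\gamma\in\Gamma$.
\begin{itemize}
\item Suppose some $f_\gamma$ vanishes on no component of $X_c$. If $c=n$, then
$V$ is empty. If $c<n$, put $g_{c+1}=f_\gamma$ and continue.
\item Suppose every $f_\gamma$ vanishes on some component. There are at most
$d^n$ components, so $s$ of the $f_\gamma$ vanish on the same one. Then all the
$f_i$ vanish on it. Since $V\subseteq X_c$, we have $\dim V=n-c$.
\end{itemize}
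In total we make at most $n(|\Gamma|+1)$ tests.
\end{proof}

\subsection{Large Characteristic}\label{sec:large}

Now let $K$ have characteristic zero or greater than $d^{Cn}$. Every system below
has $O(n)$ variables and degree $d+O(1)$. The degrees and the sizes of the
candidate sets are $d^{O(n)}$, with constants independent of $C$. We choose $C$
so that $d^{Cn}$ exceeds all of them.

\subsubsection{A Point on Every Component of the Expected Dimension}

\begin{proposition}\label{prop:proper}
Given $g_1,\dots,g_c\in K[x_1,\dots,x_n]$ of degree at most $d$, where
$1\leq c\leq n$, one can compute with $d^{O(n)}$ operations a finite subset of
$\V(g_1,\dots,g_c)$ that meets every component of codimension exactly $c$.
\end{proposition}

\paragraph{The algorithm.}
Put $m=n+1$ and $N=m+c$. Take variables $y_1,\dots,y_N,\eps$, substitute
$x_i=y_i-y_m$ for $i\leq n$, and define
\[
G_j=g_j(x)-\eps\,y_{m+j}\qquad(1\leq j\leq c).
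\]
Let $\eta$ and $\alpha=(\alpha_1,\dots,\alpha_{2N})$ be parameters. Consider the
following square system in the unknowns $y,\eps,\lambda_1,\dots,\lambda_c$:
\begin{equation}\label{eq:lagrange}
\begin{aligned}
G_j&=0&&(1\leq j\leq c),\\
\alpha_i(y_i-1)+\alpha_{N+i}\,y_i
 &=y_i(y_i-1)\textstyle\sum_j\lambda_j\,\partial G_j/\partial y_i&&(1\leq i\leq N),\\
\eta&=\eps\textstyle\sum_j\lambda_j\,\partial G_j/\partial\eps.
\end{aligned}
\end{equation}
Its equations have degree at most $d+2$. Put $\Delta=2^{2N+1}(d+2)^{N+c+1}$.

For each of $2N(2N+1)\Delta+1$ values $\tau\in K$, set
$\alpha=(\tau,\tau^2,\dots,\tau^{2N})$. Apply Lemma~\ref{lem:limit} to
\eqref{eq:lagrange} to obtain limits of $y$ at $\eta=0$. Convert these to points
$x$, and output those that lie in $\V(g_1,\dots,g_c)$. This takes $d^{O(n)}$
operations.

\paragraph{The critical variety.}
To prove correctness, fix a component $Z$ of codimension $c$. The varieties below
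are defined over $\ov K$, and we allow their points to have coordinates in a
large algebraically closed extension.

Let $Z'\subseteq\A^N$ be the preimage of $Z$ under $y\mapsto x$. It is
irreducible of dimension $m$. It is invariant under translation by
$(1,\dots,1)$, so every $y_i$ is nonconstant on it. Put
\[
h_i=y_i,\qquad h_{N+i}=y_i-1,\qquad\TT=\{y\in\A^N:h_1\cdots h_{2N}\neq0\}.
\]
The variety $\V(G)\cap\{\eps\neq0\}$ is smooth and irreducible, with coordinates
$y_1,\dots,y_m,\eps$. Every component of $\V(G)$ has dimension at least $m+1$,
whereas $Z'\times\{0\}$ is a component of $\V(G,\eps)$ of dimension $m$. So
$Z'\times\{0\}$ lies in the closure of
\[
U:=\V(G)\cap\{y\in\TT,\ \eps\neq0\}.
\]

Let $B=\A^{2N+1}$, with coordinates $(\eta,\alpha)$. Define
$\mathcal X\subseteq U\times B$ by the condition that
\begin{equation}\label{eq:form}
\eta\,\frac{\dd\eps}{\eps}+\sum_{i=1}^{2N}\alpha_i\frac{\dd h_i}{h_i}=0
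\end{equation}
on the tangent space of $U$. The logarithmic differentials here span the
cotangent space. So $\mathcal X$ is a vector bundle over $U$, and is irreducible
of dimension $2N+1$. The $\dd G_j$ are independent on $U$. Hence $\mathcal X$ is
isomorphic, by forgetting $\lambda$, to the part of the solution set of
\eqref{eq:lagrange} that lies over $U$.

It follows that $\mathcal X$ has degree at most $(d+2)^{N+c+1}$. Its closure $Y$
in $\PP^{N+1}\times\PP^{2N+1}$ has degree at most $\Delta$ in the Segre
embedding, because Segre hyperplanes restrict to affine quadrics. Define
\[
\ov W=Y\cap(\PP^{N+1}\times B),\qquad W=Y\cap(\TT\times\A^1\times B),
\]
and let $\Sigma\subseteq B$ be the image of $\ov W\setminus W$. This is the set
of bad parameters. It is closed, and $W\to B$ is proper and affine, hence finite,
over $B\setminus\Sigma$. The set $\ov W\setminus W$ is cut out by a union of
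$2N+1$ hyperplanes of $\PP^{N+1}$. Therefore $\deg\Sigma\leq(2N+1)\Delta$.

\begin{claim}\label{claim:residue}
\begin{enumerate}
\item If $\alpha_1,\dots,\alpha_{2N}$ are linearly independent over the prime
field, then $(0,\alpha)\notin\Sigma$.
\item At every point of $W$ where $\eps=0$, we have $\eta=0$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\omega\in\ov W$. By Lemma~\ref{lem:curve}, there is an irreducible curve in
$Y$ through $\omega$ that meets $\mathcal X$ and has degree at most $\Delta$. Let
$v$ be the valuation at a point of its normalization above $\omega$. The
functions $\eps$ and $h_i$ are nonzero on the curve and are ratios of linear
forms. So their valuations have absolute value at most $\Delta$. In particular, a
nonzero valuation stays nonzero in $K$.

The identity \eqref{eq:form} holds as an identity of rational differentials on
the curve. The functions $\eta$ and $\alpha_i$ are regular at $v$. Taking
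residues gives
\begin{equation}\label{eq:res}
\eta(\omega)\,v(\eps)+\sum_i\alpha_i(\omega)\,v(h_i)=0.
\end{equation}

If all the $v(h_i)$ are zero, then $y$ tends to a point of $\TT$, and
$\eps=g_1(x)/y_{m+1}$ has a finite limit. Thus $\omega\in W$. So if
$\omega\notin W$ and $\eta(\omega)=0$, then \eqref{eq:res} is a nontrivial
relation among the $\alpha_i(\omega)$ over the prime field. This proves (1).

If $\omega\in W$ and $\eps(\omega)=0$, then all the $v(h_i)$ are zero and
$v(\eps)>0$. Now \eqref{eq:res} gives (2).
\end{proof}

\begin{claim}\label{claim:over}
If $(0,\alpha)\notin\Sigma$, then $W$ has a point over $(0,\alpha)$ with
$y\in Z'$.
\end{claim}

\begin{proof}
For any $\rho\in\A^N$, the parameters
\[
\eta=0,\qquad\alpha_i=\rho_iy_i,\qquad\alpha_{N+i}=-\rho_i(y_i-1)
\]
satisfy \eqref{eq:form} at every point of $U$. By closure, they also give points
of $W$ over $(Z'\cap\TT)\times\{0\}$.

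Take $y^*$ to be a generic point of $Z'$ over $\ov K$, and take $\rho$
algebraically independent over $\ov K(y^*)$. Call the resulting point $\omega^*$.
Each $y_i^*$ is transcendental, so the coordinates $\alpha_i(\omega^*)$ are
linearly independent over the prime field. By Claim~\ref{claim:residue}(1),
$\omega^*$ does not lie over $\Sigma$.

Let $\Lambda$ be a component of $W\cap\{\eps=0\}$ containing $\omega^*$. It has
dimension $2N$. Its image in $x$-space is irreducible, lies in
$\V(g_1,\dots,g_c)$, and contains a generic point of the component $Z$. So the
image lies in $Z$. By Claim~\ref{claim:residue}(2), $\Lambda$ maps into the
hyperplane $\{\eta=0\}$ of $B$, which also has dimension $2N$. This map is finite
away from $\Sigma$, and $\omega^*$ lies away from $\Sigma$. Therefore its image
contains $\{\eta=0\}\setminus\Sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:proper}]
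Apply Claim~\ref{claim:residue}(1) with a transcendental $\tau$. It shows that
the curve $\{(0,\tau,\dots,\tau^{2N})\}$ is not contained in $\Sigma$. So the
curve meets $\Sigma$ in at most $2N(2N+1)\Delta$ points, and one of the $\alpha$
tried by the algorithm has $(0,\alpha)\notin\Sigma$. Let $\omega$ be the point
given by Claim~\ref{claim:over}.

Consider the preimage in $W$ of the line $\A^1\times\{\alpha\}\subseteq B$. It is
defined by $2N$ equations, so each component through $\omega$ has dimension at
least one. By finiteness, such a component is a curve on which $\eta$ is
nonconstant. By Claim~\ref{claim:residue}(2), its generic point has $\eps\neq0$,
and hence lies in $\mathcal X$.

A branch of this curve at $\omega$ gives a solution of \eqref{eq:lagrange} over
$\ov{K((\eta))}$ that lies over $U$. This solution is isolated, because the
generic point of the line is outside $\Sigma$. Its coordinates $y$ tend to
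$y(\omega)\in Z'$. By Lemma~\ref{lem:limit}, the algorithm outputs a point of
$Z$.
\end{proof}

\subsubsection{From Points to Dimension}

\begin{proposition}\label{prop:all}
With $(sd^n)^{O(1)}$ operations, one can compute a finite subset of
$V=\V(f_1,\dots,f_s)$ that meets every component of $V$.
\end{proposition}

\begin{proof}
We construct linear combinations $g_1,\dots,g_n$ of the $f_i$ such that each
$\V(g_1,\dots,g_c)\setminus V$ is empty or has pure codimension $c$. Start with a
nonzero $f_i$.

Given $g_1,\dots,g_c$, apply Proposition~\ref{prop:proper} to
$(g_1,\dots,g_c,\,x_{n+1}f_i-1)$ for each $i$, and forget the last coordinate.
This gives a finite set outside $V$ that meets every component of
$\V(g_1,\dots,g_c)\setminus V$. Each of its points excludes at most $s-1$ values
of $\gamma$. So we can find an $f_\gamma$ that is nonzero on the whole set, and
we put $g_{c+1}=f_\gamma$.

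Let $Z$ be a component of $V$, of codimension $c$. It lies in a component $Z_1$
of $\V(g_1,\dots,g_c)$. If $Z_1\not\subseteq V$, then $Z_1$ has codimension $c$.
This would force $Z_1=Z\subseteq V$, a contradiction. So $Z_1\subseteq V$, and
$Z_1=Z$. It therefore suffices to apply Proposition~\ref{prop:proper} to
$g_1,\dots,g_c$ for every $c$, and to keep the points that lie in $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Proposition~\ref{prop:all} decides emptiness. It also decides finiteness, as
follows. On a finite variety defined in degree $d$, each coordinate takes at most
$d^n$ values. An infinite one contains an irreducible curve of degree at most
$d^n$, by Lemma~\ref{lem:curve}. Some coordinate is nonconstant on this curve,
and it omits at most $d^n$ values, since the curve has at most that many branches
at infinity. So it suffices to test $2d^n+1$ values of each coordinate.

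Suppose $V\neq\emptyset$, and let $P$ be the set from
Proposition~\ref{prop:all}. For each $a\in P$, do the following over $K(a)$,
starting from $V_0=V$. If $V_j$ is finite, stop and put $r(a)=j$. Otherwise,
apply Proposition~\ref{prop:all} to the equations of $V_j$ together with
$x_{n+1}(x_i-a_i)-1$, for each $i$. This yields a finite set that avoids $a$ and
meets every positive-dimensional component of $V_j$. Choose $\gamma$ such that
the hyperplane
\[
H=\Big\{x:\sum_{i=1}^n\gamma^{i-1}(x_i-a_i)=0\Big\}
\]
misses this set, and put $V_{j+1}=V_j\cap H$.

Each step lowers the dimension, so $r(a)\leq\dim V$. Each hyperplane passes
through $a$, so it lowers the local dimension at $a$ by at most one. Some
$a\in P$ lies on a component of maximal dimension. Hence
$\dim V=\max_{a\in P}r(a)$.

All the hyperplanes for a given $a$ are defined over $K(a)$, so field extensions
do not accumulate. The total number of operations is $(sd^n)^{O(1)}$.
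\end{proof}

\subsection{Combining the Two Algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $p\leq d^{Cn}$, use Theorem~\ref{thm:small}. Otherwise use
Theorem~\ref{thm:large}; each field operation costs $(\log q)^{O(1)}$ bit
operations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
A polynomial $h$ vanishes on $V$ if and only if
$\V(f_1,\dots,f_s,x_{n+1}h-1)$ is empty. This proves (1).

For (2), extend the field so that it has more than $2nd^n$ elements. An extension
is needed only if $p\leq2nd^n$, so it can be constructed in the stated time.
Suppose $r=\dim V\geq1$, and let $Z$ be a component of dimension $r$. Pick a
point on each $r$-dimensional component of $V$, and on each component of
$\ov Z\cap\V(x_0)\subseteq\PP^n$. This gives at most $2d^n$ points.

For all but $2nd^n$ values of $\gamma$, the hyperplane
$H=\V(\sum_{i=0}^n\gamma^ix_i)$ misses these points. Then $H$ contains no
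$r$-dimensional component of $V$, and $\ov Z\cap H$ is not contained in
$\V(x_0)$. So $\dim(V\cap H)=r-1$. Theorem~\ref{thm:main} finds a hyperplane with
this property among the candidates. Repeat $r$ times.
\end{proof}

\section{Application to Algebraic Independence}\label{sec:indep}

When the candidate component is a linear space, its witness is a determinant. In
that case the Cartier operator is needed only in the proof.

\begin{lemma}\label{lem:linear}
Let $R$ be a polynomial ring over a perfect field of characteristic $p$, and let
$\ell_1,\dots,\ell_c$ be some of its variables. Let $M$ be a $c\times c$ matrix
of forms of equal degree, and put $g=M\ell$ and $I=(g_1,\dots,g_c)$. Then
$\pp=(\ell)$ is a minimal prime of $I$ if and only if $\det M\notin I$.
\end{lemma}

\begin{proof}
Put $w=\det M$. If $\pp$ is minimal over $I$, then $[w/g]=[1/\ell]\neq0$, and so
$w\notin I$.

Suppose $\pp$ is not minimal over $I$. Wiebe's theorem \cite{Wie69} states that
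the zeroth Fitting ideal of the maximal ideal of a Noetherian local ring is zero
unless the ring is a zero-dimensional complete intersection. The ring
$R_\pp/IR_\pp$ has positive dimension, and $w$ lies in that Fitting ideal. Hence
$hw\in I$ for some form $h\notin\pp$. It remains to remove the factor $h$.

We use the following standard fact: if $A\ell=A'\ell=b$ for square matrices
$A,A'$, then $\det A\equiv\det A'\pmod{(b)}$. To see this, change one row at a
time. Since $\ell$ is a regular sequence, the difference of the rows is
$\iota(\beta)$ for some $\beta\in\bigwedge^2R^c$, where $\iota$ is contraction
with $\ell$. Let $\gamma$ be the wedge product of the other rows. Then
$\gamma\wedge\beta=0$, so
$\gamma\wedge\iota(\beta)=\pm\iota(\gamma)\wedge\beta$. The right side has
coefficients in $(b)$.

Take a power $Q$ of $p$ with $Q>\deg h$, and let $M^{(Q)}$ be the matrix of
$Q$-th powers of the entries of $M$. Both $\mathrm{diag}(g_j^{Q-1})\,M$ and
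$M^{(Q)}\,\mathrm{diag}(\ell_j^{Q-1})$ send $\ell$ to $(g_1^Q,\dots,g_c^Q)$.
Therefore
\[
(g_1\cdots g_c)^{Q-1}w\equiv(\ell_1\cdots\ell_c)^{Q-1}w^Q
\pmod{(g_1^Q,\dots,g_c^Q)}.
\]
Multiplying by $h$ and using $hw\in I$, we obtain
\begin{equation}\label{eq:frob}
h\,(\ell_1\cdots\ell_c)^{Q-1}w^Q\in(g_1^Q,\dots,g_c^Q).
\end{equation}

The ring $R$ is free over its subring of $Q$-th powers, with basis the monomials
whose exponents are all less than $Q$. Since $h\notin\pp$, it has a monomial
$\mu$ that involves no $\ell_j$. Then $\mu(\ell_1\cdots\ell_c)^{Q-1}$ is a basis
element. By homogeneity, its coefficient in $h(\ell_1\cdots\ell_c)^{Q-1}$ is a
nonzero constant. Taking this coefficient in \eqref{eq:frob} gives
$w^Q=\sum_jg_j^Qb_j^Q$ for some $b_j\in R$. Thus $w=\sum_jg_jb_j\in I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
Both conditions are unchanged by passing to $\ov K$. Apply
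Lemma~\ref{lem:linear} to \eqref{eq:bez}, using $x_0$, $x'$ and
$\ell_j=x_j-x_j'$ as the variables. The prime $(\ell)$ is minimal over $(g)$ if
and only if the diagonal is a component of $\{(x,x'):f(x)=f(x')\}$. This holds if
and only if a generic point of $\A^n$ is isolated in its fiber under $f$. That,
in turn, is equivalent to the algebraic independence of $f_1,\dots,f_n$.

The membership test is a linear system on forms of degree $n(d-1)$ in $2n+1$
variables, so it has size $d^{O(n)}$. A set of $r\leq n$ polynomials is
independent if and only if some $n-r$ of the variables extend it to an
independent $n$-tuple. There are at most $2^n$ choices of variables. Adding the
input polynomials greedily now gives the transcendence degree.
\end{proof}

\section{Open Problems and Future Directions}\label{sec:open}

\begin{enumerate}
\item Lemma~\ref{lem:coeff} lifts the input to characteristic zero. Is there an
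algorithm with $d^{O(n)}$ field operations over \emph{every} field, including
infinite fields of characteristic between $d^{\omega(1)}$ and $d^{O(n)}$?
\item The subspace in Corollary~\ref{cor:apps} need not evade the part of $\ov V$
at infinity. Can an affine Noether normalization, or the full equidimensional
decomposition, be found deterministically in time $d^{O(n)}$ in positive
characteristic?
\item We have not optimized the constant in the exponent. Can it match that of
the best randomized algorithms?
\item The system in Theorem~\ref{thm:indep} is highly structured. Does it lead to
a faster independence test for polynomials given by circuits?
\end{enumerate}

\end{document}
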